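\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\one{{\mathbf 1}}
\def\cH{{\mathcal H}}
\def\cN{{\mathcal N}}
\def\cW{{\mathcal W}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\eps{\varepsilon}

\begin{document}

\title[Representable spaces without stable norms]
{Representable Banach spaces without stable norms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A Banach space whose norm has the double limit property (a stable
space) is reflexively representable as a topological group. We prove
that the converse fails, even up to isomorphism and even for unitary
representations: there is a Banach space which embeds into $L_p$ for
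every $p<1$, hence into the unitary group, and has no equivalent
stable norm. We also construct a uniformly convex, reflexively
representable space with no equivalent stable norm, and a stable
uniformly convex space $Y$ such that all reflexive representations
of the generalized Heisenberg group $H(Y)$ are trivial on the center.
\end{abstract}

\maketitle

\section{Stable norms and representable groups}

For a Banach space $V$ let $Is(V)$ be its group of linear isometries
with the strong operator topology. A topological group is {\it
reflexively} ({\it unitarily}) {\it representable} if it embeds into
$Is(V)$ for a reflexive (Hilbert) space $V$. We apply these terms to
the additive groups of real Banach spaces.

\begin{defin}
Let $X$ be a normed space. Denote by $\cW(X)$ the class of functions
$f:X\to\R$ which are bounded on bounded sets and satisfy
$$\lim_n\lim_m f(x_n+y_m)=\lim_m\lim_n f(x_n+y_m)$$
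for all bounded sequences for which both sides exist. The space $X$,
or its norm, is {\it stable} (Krivine and Maurey \cite{KM}) if the
norm belongs to $\cW(X)$.
\end{defin}

The following known facts will be used.

\begin{lemma}\label{facts}
\begin{enumerate}
\item (\cite{Gr,Sh,Me1}) A group is reflexively representable iff
its weakly almost periodic (wap) functions separate the neutral
element from closed sets. A bounded continuous function on $X$ is
wap iff it has the double limit property for all pairs of sequences.
\item (\cite{KM}) Let $1\le r<\infty$. Then $\ell_r$-sums of stable
spaces are stable, and $L_r(\mu;E)$ is stable if $E$ is separable
and stable.
\item (\cite{Sch}) For $0<p\le2$ the function $e^{-\|x\|^p}$ is
positive definite on $L_p$. Hence $L_p$ is unitarily representable
and $\|x\|^p$ has the double limit property.
\item (\cite{JS}) There is an absolute constant $C$ such that
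independent mean zero random variables with $\E|\sum X_i|\le2$
satisfy $\sum\E\min(|X_i|,X_i^2)\le C$.
\end{enumerate}
\end{lemma}

By (1), the space $X$ is reflexively representable as soon as some
continuous $N\in\cW(X)$ is equivalent to the norm. Indeed, $1/(1+N)$
is then wap, because both of its double limits vanish when one of
the sequences tends to infinity. In particular all stable spaces are
reflexively representable. This is how Megrelishvili
\cite{Me1,Me2} treated $L_4$ and its Heisenberg group in answering a
question of Shtern.

Is the converse true? That is, {\it must a reflexively representable
Banach space have an equivalent stable norm?} The question is
implicit in the work of Raynaud \cite{Ra} on invariant stable
metrics. Such a metric, compatible with the topology, exists exactly
on the reflexively representable spaces \cite{BBF}. The classical
spaces without stable renormings, $c_0$ and Tsirelson's space, are
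not reflexively representable \cite{Ra,FG,BBF}.

The unitarily representable separable spaces are the subspaces of
$L_0$, or equivalently of $L_p$ with $0<p<1$ \cite{AMM,Ni}. For them
the question is a weak form of the one asked by Kwapie\'n in 1969,
namely whether they all embed into the particular stable space
$L_1$. On that problem see \cite{Ka,Ko,AKR}.

We answer the question negatively both for unitarily representable
spaces (Theorem \ref{main}) and for uniformly convex spaces (Theorem
\ref{uc}). Both examples are extensions of a stable space by a
Hilbert space, in the tradition of \cite{ELP,Ri,KP}.

Throughout, $C$ denotes absolute constants which may change from
line to line, and $|h|$ is the norm in a Hilbert space.

\section{Tied sets}

We use the calculus of types of \cite{KM} in the language of
ultrafilters. An ultrafilter on $X$ is {\it bounded} if it contains
a bounded set. For bounded ultrafilters put
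$\fp(f)=\lim_{x\to\fp}f(x)$ and define an associative sum by
$$(\fp+\fq)(f)=\lim_{x\to\fp}\lim_{y\to\fq}f(x+y).$$
Grothendieck's criterion \cite{Gr} says that a function $f$, bounded
on bounded sets, lies in $\cW(X)$ iff $(\fp+\fq)(f)=(\fq+\fp)(f)$
for all such $\fp,\fq$.

\begin{defin}
Write $\fp\approx\fq$ if $\fp(f)=\fq(f)$ for every $f\in\cW(X)$.
Bounded sets $M_i\subset X$ are {\it tied} if there are ultrafilters
$\fp_i\ni M_i$ with $\fp_i\approx\fp_j$ for all $i,j$.
\end{defin}

Thus $\fp+\fq\approx\fq+\fp$. The class $\cW(X)$ is translation
invariant, so $\fp\approx\fp'$ implies $\fq+\fp\approx\fq+\fp'$, and
then also $\fp+\fq\approx\fp'+\fq$. If $S:X\to X'$ is a bounded
operator and $f\in\cW(X')$, then $f\circ S\in\cW(X)$. Hence bounded
operators preserve $\approx$ and take tied sets to tied sets.

We work with words over a finite alphabet. The length of $\sigma$ is
$|\sigma|$, and $\sigma\preceq\sigma'$ means that $\sigma'$ extends
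$\sigma$. A nonempty word $e$ has a parent $e^-$.

The next result is our obstruction to stability. It concerns a
martingale with a drift whose direction depends on the past. A stable
norm cannot see this dependence, and so it adds up the drifts as if
they were the same on all branches.

\begin{thm}\label{obstruction}
Let $X$ be a normed space and fix an alphabet with $b$ letters.
Suppose that bounded sets $M_\sigma\subset X$ $(|\sigma|<K)$ and sets
$\cN_\sigma\subset X$ $(|\sigma|\le K)$, with
$\cN_\emptyset=\{x_0\}$, satisfy:
\begin{itemize}
\item[(i)] for each $k$ the sets $M_\sigma$ with $|\sigma|=k-1$ are
tied;
\item[(ii)] for $x\in\cN_\sigma$ and $g\in M_\sigma$ there are
$x_\tau\in\cN_{\sigma\tau}$, one for each letter $\tau$, such that
$x+g=\frac1b\sum_\tau x_\tau$.
\end{itemize}
If $\nu\in\cW(X)$ is subadditive and $\|x\|\le\nu(x)\le D\|x\|$, then
$$\inf\|x_0+g_1+\dots+g_K\|\le
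D\sup\{\|x\|:x\in\cN_\sigma,\ |\sigma|=K\},$$
where the infimum is over $g_k\in\bigcup_{|\sigma|=k-1}M_\sigma$.
\end{thm}

\begin{proof}
Let $\fp_\sigma\ni M_\sigma$ be ultrafilters given by (i), and let
$\fq_k$ be one of the $\fp_\sigma$ with $|\sigma|=k-1$. Put
$\Phi_K=\nu$, and for $k<K$
$$\Phi_k(x)=b^{k-K}\lim_{v\to\fq_{k+1}+\dots+\fq_K}
\nu\big(b^{K-k}(x+v)\big).$$
Let $|\sigma|=k-1$ and $x\in\cN_\sigma$. In the definition of
$\Phi_{k-1}(x)$ we may replace $\fq_k$ by $\fp_\sigma$. For
$g\in M_\sigma$ and any $v$, condition (ii) gives
$b(x+g+v)=\sum_\tau(x_\tau+v)$. By subadditivity,
$$\Phi_{k-1}(x)\le\lim_{g\to\fp_\sigma}\frac1b\sum_\tau\Phi_k(x_\tau)
\le\sup\{\Phi_k(x'):x'\in\cN_{\sigma'},\ |\sigma'|=k\}.$$
So $\Phi_0(x_0)$ is at most the right side of the asserted
inequality. Since $\nu\ge\|\cdot\|$, it is at least the left side.
\end{proof}

\section{An application: unitarily representable spaces}

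\begin{thm}\label{main}
There is a separable Banach space $X$ with the following properties.
\begin{itemize}
\item[(a)] $X$ is isomorphic to a subspace of $L_p[0,1]$ for every
$0<p<1$. In particular $X$ is unitarily representable.
\item[(b)] No subadditive function in $\cW(X)$ is equivalent to the
norm. In particular $X$ has no equivalent stable norm.
\end{itemize}
\end{thm}

Thus $X$ has an invariant stable metric bi-Lipschitz equivalent to
$\|x-y\|^p$ for every $p<1$, but not for $p=1$. Assertion (b)
excludes an embedding of $X$ into $L_1$, and equally into every
other stable space.

The space $X$ will be a sum of pieces $X_K$. Fix $K\ge2$ and a large
multiple $m$ of $2K^2$. Put
\begin{gather*}
B=K^2,\qquad w=B^m,\qquad Q=(8w)^K,\\
a_k=2^{K-k+1}K^2\quad(1\le k\le K),\qquad b=20Kw^2Q^2a_1.
\end{gather*}
The alphabet is $[b]=\{1,\dots,b\}$.

Let $\ell=m/(2K^2)$. A given linear order on $[m]$ agrees on some
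$\ell$-element subset with at most $2^mm!/\ell!$ orders. So a greedy
choice, as in the Gilbert--Varshamov bound, produces $\ell!/2^m$
orders no two of which agree on such a subset. For fixed $K$ this
number grows superexponentially in $m$, while $b^K$ grows
exponentially. We can therefore fix $m$ and assign to the words
$\sigma$, $|\sigma|<K$, linear orders $<_\sigma$ on $[m]$ such that
the orders of two distinct words of equal length agree on no
$\ell$-element subset.

Each $<_\sigma$ gives a partial order on $I=[m]\times\N$: the point
$(r,i)$ precedes $(r',i')$ if $r<_\sigma r'$ and $i<i'$. We speak of
$\sigma$-chains and $\sigma$-antichains. Let $S_\sigma$ be the set of
$\sigma$-chains $s=\{(r,i_r):r\in[m]\}$ with $m$ elements. Let
$\cH=\cH_1\oplus\dots\oplus\cH_K$ be an orthogonal sum of copies of
$\ell_2(I)$. For $|\sigma|=k-1$ put
$$g_k(s)=m^{-1/2}\one_s\in\cH_k,\qquad
M_\sigma=\{g_k(s):s\in S_\sigma\}.$$
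For fixed $k$ these sets of unit vectors are tied. Indeed, let
$\fp_r$ be the image of a free ultrafilter on $\N$ under
$i\mapsto m^{-1/2}\one_{\{(r,i)\}}$. The sum of $\fp_1,\dots,\fp_m$,
taken in the order $<_\sigma$, contains $M_\sigma$, and all these
sums are equivalent.

To each $\sigma$, $|\sigma|<K$, attach random variables $\eta_c$
$(c\in I)$, uniform in $\Z/B\Z$, and $t_j$ $(j\in G:=(\Z/B\Z)^m)$,
uniform in $[b]$. All the variables, for all $\sigma$, are
independent. For $s\in S_\sigma$ and $\tau\in[b]$ put
$\eta(s)=(\eta_{(r,i_r)})_r\in G$ and
$$R_s=w\,\one_{\{\eta(s)=0\}},\qquad
\gamma_\sigma(s,\tau)=b\,\one_{\{t_{\eta(s)}=\tau\}}.$$
These are nonnegative functions of mean one, and
\begin{equation}\label{partition}
\frac1b\sum_\tau\gamma_\sigma(s,\tau)=1.
\end{equation}
Let $Z_\sigma\subset L_1$ be the linear span of the $R_s$,
$s\in S_\sigma$.

\begin{lemma}\label{chains}
For $|\sigma|=k-1$ the rule $R_s\mapsto g_k(s)$ defines an operator
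$J:Z_\sigma\to\cH_k$. For each $h\in\cH$ with $|h|\le1$ there are
numbers $\alpha_\sigma\in[0,1]$ and a set $P(h)$ of at most $2K^2$
nonempty words, no two with the same parent, such that:
\begin{enumerate}
\item $|\langle h,Jf\rangle|\le C(\alpha_\sigma+1/K)\|f\|_1$ for
$f\in Z_\sigma$; in particular $\|J\|\le C$;
\item on each branch $e_1\prec\dots\prec e_K$ we have
$\sum_{e_k\notin P(h)}\alpha_{e_k^-}\le5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f=\sum\lambda_sR_s$, $\|f\|_1\le1$, and
$z=\sum\lambda_s\one_s$. A $\sigma$-antichain $\Delta$ meets each
$s\in S_\sigma$ at most once. Hence
$$\E(f\mid\eta_c,\ c\in\Delta)-\E f
=\sum_{c\in\Delta}z_c\big(B\one_{\{\eta_c=0\}}-1\big).$$
So $f$ determines $z$, and $Jf=m^{-1/2}z$ is well defined. By Lemma
\ref{facts}(4),
$$\sum_{c\in\Delta}\min(|z_c|,Bz_c^2)\le C.$$
Write $z=z'+z''$, where $z'$ keeps the coordinates of modulus at
least $1/B$. The $m$ sets $\{r\}\times\N$ are antichains, so
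$m^{-1/2}|z''|\le C/K$. Also $\sum_{c\in\Delta}|z'_c|\le C$ for every
antichain $\Delta$.

Let $h^k$ be the component of $h$ in $\cH_k$ and put
$$\beta_\sigma=m^{-1/2}\sup\Big\{\sum_{c\in\Gamma}|h^k_c|:
\Gamma\text{ is a $\sigma$-chain}\Big\}\le1.$$
We use Mirsky's layering of a finite poset. For $c$ in the support of
$z'$ let $F(c)$ be the largest $|h^k|$-weight of a chain in this
support with top element $c$. The sets
$\Delta_t=\{c:F(c)-|h^k_c|<t\le F(c)\}$ are antichains, and they are
empty for $t>m^{1/2}\beta_\sigma$. Therefore
$$\sum_c|h^k_cz'_c|=\int_0^\infty\sum_{c\in\Delta_t}|z'_c|\,dt
\le Cm^{1/2}\beta_\sigma.$$
This gives (1), with $\alpha_\sigma=\beta_\sigma$ if
$\beta_\sigma>1/K$ and $\alpha_\sigma=0$ otherwise.

Take $n\le2K^2$ distinct words $\sigma$ of length $k-1$, and a
$\sigma$-chain $\Gamma_\sigma$ for each. Two of these chains have
fewer than $\ell$ common points. So the Gram matrix of the vectors
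$m^{-1/2}\operatorname{sign}(h^k)\one_{\Gamma_\sigma}$ has norm at
most $1+n\ell/m\le2$, and $\sum\beta_\sigma^2\le2|h^k|^2$ over these
words. It follows that fewer than $2K^2$ words of length $k-1$ have
$\alpha_\sigma>0$, and that their $\alpha_\sigma^2$ add up to at most
$2|h^k|^2$. Summing over $k$ we get $\sum_\sigma\alpha_\sigma^2\le2$.
So at most $2K^2$ of all the $\alpha_\sigma$ are nonzero.

Now we use the heavy path decomposition of \cite{ST}. Put
$A_\sigma^2=\sum_{\sigma'\succeq\sigma}\alpha_{\sigma'}^2$. For each
$\sigma$ with $\alpha_\sigma>0$ put into $P(h)$ one child
$\sigma\tau$ with the largest $A_{\sigma\tau}$. If a branch leaves
such a $\sigma$ through another child, then $A^2$ is at least halved.
As $\alpha_\sigma\le A_\sigma$, the sum in (2) is at most
$\sum_{n\ge0}(2\cdot2^{-n})^{1/2}<5$.
\end{proof}

Define spaces $V_\sigma\subset L_1$ by downward induction. If
$|\sigma|=K$, then $V_\sigma$ consists of the constants. Otherwise
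$V_\sigma$ is spanned by the products $\gamma_\sigma(s,\tau)v$ with
$s\in S_\sigma$, $\tau\in[b]$, $v\in V_{\sigma\tau}$. By
\eqref{partition}, $V_\sigma$ contains the constants, and each
$y\in V_\sigma$ is a finite sum
\begin{equation}\label{expansion}
y=\E y+\sum_{s,\tau}\gamma_\sigma(s,\tau)v_{s,\tau},\qquad
v_{s,\tau}\in V_{\sigma\tau},\quad\sum_\tau\E v_{s,\tau}=0.
\end{equation}
Put
$$y^\tau=\sum_sv_{s,\tau}\in V_{\sigma\tau},\qquad
f^\tau=\sum_s(\E v_{s,\tau})R_s\in Z_\sigma,$$
and $n(\tau)=\max(\|y^\tau\|_1,\|f^\tau\|_1)$.

\begin{lemma}\label{step}
We have $\sum_\tau n(\tau)\le4w\|y\|_1$. If $S\subset[b]$ and
$20Kw^2\#S\le b$, then $\sum_{\tau\in S}n(\tau)\le(1+1/K)\|y\|_1$.
\end{lemma}

In particular $y^\tau$ and $f^\tau$ do not depend on the choice of
\eqref{expansion}, and they are linear in $y$.

\begin{proof}
Regard $y$ as a function of $(t_j)_{j\in G}$ with values in the
$L_1$-space of the remaining variables. Write $\|\cdot\|$ for the
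norm of that space. Put
$$F_j(\tau)=w\sum_s\one_{\{\eta(s)=j\}}v_{s,\tau},\qquad
\bar F_j=\frac1b\sum_\tau F_j(\tau),\qquad
\zeta_j(\tau)=\frac bw\big(F_j(\tau)-\bar F_j\big).$$
Then $y=\bar y+\sum_j\zeta_j(t_j)$, where $\bar y$ is the mean of $y$
over all $t_j$. The number $d(\tau)=\|F_j(\tau)-\bar F_j\|$ does not
depend on $j$, as we see by translating each $\eta_{(r,i)}$ by $j_r$.
Averaging over the $t_l$ with $l\ne j$ gives
\begin{equation}\label{crude}
\frac1w\sum_\tau d(\tau)=\E\|\zeta_j(t_j)\|\le2\|y\|_1.
\end{equation}

Let $S$ be nonempty and $\delta=\#S/b$, so that
$w^2\delta\le1/(20K)$. The $w$ events
$\{t_j\in S,\ t_l\notin S\text{ for }l\ne j\}$ are disjoint. Put
$$v_j=\bar y+\sum_{l\ne j}\E\big(\zeta_l(t_l)\mid t_l\notin S\big).$$
By \eqref{crude}, $\|v_j\|\le4w\|y\|_1$. Jensen's inequality on these
events gives
\begin{align*}
\|y\|_1&\ge(1-\delta)^{w-1}\sum_j\frac1b\sum_{\tau\in S}
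\|\zeta_j(\tau)+v_j\|\\
&\ge(1-\delta)^{w-1}
\Big(\sum_{\tau\in S}d(\tau)-4w^2\delta\|y\|_1\Big).
\end{align*}
Hence $\sum_{\tau\in S}d(\tau)\le(1+6w^2\delta)\|y\|_1$.

It remains to compare $n(\tau)$ with $d(\tau)$. The conditional
expectation of $F_0(\tau)-\bar F_0$ given the variables $\eta_c$ of
$\sigma$ is $f^\tau$. Its conditional expectation given the variables
attached to the words $\succeq\sigma\tau$ is
$y^\tau-(y^\tau-\E y^\tau)/b$. So $n(\tau)\le d(\tau)/(1-2/b)$.
Together with \eqref{crude} this gives the first assertion. Since
$1/b\le\delta$ and $(1+6w^2\delta)(1+4\delta)\le1+1/K$, it also gives
the second.
\end{proof}

For $y\in V_\emptyset$ put $y_\emptyset=y$. Let $y_{\sigma\tau}$ and
$f_{\sigma\tau}$ be the functions $y^\tau$ and $f^\tau$ obtained from
$y_\sigma$. Thus $f_e\in Z_{e^-}$ depends linearly on $y$, for every
word $e$ with $1\le|e|\le K$. Induction on the levels, using Lemma
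\ref{step}, gives
\begin{equation}\label{total}
\sum_e\|f_e\|_1\le Q\|y\|_1.
\end{equation}
Let $\mathcal A$ be a set of at most $a_1Q^2$ pairwise incomparable
words. At each $\sigma$, at most $a_1Q^2$ children belong to
$\mathcal A$ or have an extension in $\mathcal A$. So the same
induction, with the second assertion of the lemma, gives
\begin{equation}\label{antichain}
\sum_{e\in\mathcal A}\|f_e\|_1\le(1+1/K)^K\|y\|_1\le3\|y\|_1.
\end{equation}

We can now define the space $X_K=V_\emptyset\oplus\cH$. Put
$$\Lambda_h(y)=\sum_{e\in P(h)}\langle h,Jf_e\rangle,\qquad
q_K(y,u)=\sup_{|h|\le1}|\langle h,u\rangle-\Lambda_h(y)|.$$
Each $\Lambda_h$ is linear, so $q_K$ is a seminorm. It is finite by
\eqref{total}, and $q_K(0,u)=|u|$. Let $X$ be the completion of the
algebraic direct sum of the $X_K$, $K\ge2$, under the norm
$$\|(y_K,u_K)_K\|=\sum_K\|y_K\|_1+
\Big(\sum_Kq_K(y_K,u_K)^2\Big)^{1/2}.$$
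This space is separable.

To obtain (a) we compare $q_K$ with a random linear map. Write
$a_e=a_{|e|}$, and let $\xi_e\in\{0,1\}$ be new independent random
variables with mean $1/a_e$. Put
$$T_K(y,u)=u+\sum_e(a_e\xi_e-1)Jf_e\in\cH.$$

\begin{lemma}\label{weak}
For $(y,u)\in X_K$ and $t>0$,
$$\P\Big(\big|\,|T_K(y,u)|-q_K(y,u)\big|>t\Big)\le C\|y\|_1/t.$$
\end{lemma}

\begin{proof}
Assume $\|y\|_1=1$. Call $e$ {\it big} if $\|f_e\|_1>1/(a_1Q)$, and
{\it small} otherwise. By \eqref{total} there are at most $a_1Q^2$
big words, and
\begin{equation}\label{small}
\sum_{e\text{ small}}a_e\|f_e\|_1^2\le1.
\end{equation}
There is a measure $\mu$ on the words of length $K$, of mass at most
$3$, such that $\|f_e\|_1\le\mu(e)$ for all big $e$. Here $\mu(e)$ is
the measure of the set of extensions of $e$. To construct it, go
through the big words by decreasing length, and at each of them add
the missing mass to one of its extensions. Then the total mass is
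$\sum_{e\in\mathcal A}\|f_e\|_1$, where $\mathcal A$ consists of the
minimal words at which mass was added. So \eqref{antichain} applies.

Along a branch, $a_e\mu(e)$ decreases by a factor of at least $2$ at
each step. Sum along the branches and integrate with respect to
$\mu$. For $t\ge1$ we get
\begin{equation}\label{three}
\begin{gathered}
\sum_{a_e\mu(e)\le t}a_e\mu(e)^2\le6t,\qquad
\sum_{a_e\mu(e)>t}\frac1{a_e}\le\frac6t,\\
\sum_{1<a_e\mu(e)\le t}\mu(e)\le3(1+\log_2t).
\end{gathered}
\end{equation}
Let $U_t$ be the set of big $e$ with $a_e\mu(e)>t$, and put
$\Omega=\sum_{e\in U_1}Jf_e$. With probability at least $1-6/t$, all
$\xi_e$ with $e\in U_t$ vanish. In that case
$$T_K(y,u)-(u-\Omega)=\sum_{e\in U_1\setminus U_t}Jf_e
+\sum_{e\notin U_t}(a_e\xi_e-1)Jf_e.$$
By \eqref{small} and \eqref{three}, the first sum has norm at most
$Ct$ and the second has second moment at most $Ct$. Hence
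\begin{equation}\label{tail}
\P\big(|T_K(y,u)-(u-\Omega)|>t\big)\le C/t\qquad(t>0).
\end{equation}

Now let $|h|\le1$. If $e\in P(h)\setminus U_1$, then
$\|f_e\|_1\le1/a_e\le1/(2K^2)$, and there are at most $2K^2$ such
words. For the words in $U_1\setminus P(h)$, Lemma \ref{chains} gives
$$\sum_{e\in U_1\setminus P(h)}|\langle h,Jf_e\rangle|
\le C\sum_{e\notin P(h)}(\alpha_{e^-}+1/K)\mu(e)\le18C.$$
So $|\langle h,\Omega\rangle-\Lambda_h(y)|\le C$ for all such $h$.
Thus $q_K(y,u)$ differs from $|u-\Omega|$ by at most $C$, and
\eqref{tail} finishes the proof.
\end{proof}

\begin{lemma}\label{embeds}
$X$ is isomorphic to a subspace of $L_p[0,1]$ for every $0<p<1$.
\end{lemma}

\begin{proof}
Let $x=(y_K,u_K)_K$ be finitely supported. Put
$$Tx=(T_K(y_K,u_K))_K,\qquad\lambda=\sum\|y_K\|_1,\qquad
q=\Big(\sum q_K(y_K,u_K)^2\Big)^{1/2}.$$
Here $Tx$ is a random vector in the orthogonal sum of the Hilbert
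spaces. We have $\big||Tx|-q\big|\le W:=(\sum W_K^2)^{1/2}$, where
$W_K$ is the variable estimated in Lemma \ref{weak}. That lemma gives
$$\P(W>t)\le\sum_K\P(W_K>t)+t^{-2}\sum_K\E\big(W_K^2\one_{\{W_K\le t\}}\big)
\le C\lambda/t.$$
So $\E W^p\le C_p\lambda^p$. It follows that $\lambda^p+\E|Tx|^p$ is
equivalent to $\|x\|^p$, with constants depending only on $p$. Thus
$x\mapsto((y_K)_K,Tx)$ extends to an isomorphic embedding of $X$ into
$\ell_1(L_1)\oplus L_p(\ell_2)$. Both $\ell_1(L_1)$ and $\ell_2$
embed isometrically into $L_p$ (see \cite{BL}), so this sum embeds
into $L_p$.
\end{proof}

Assertion (b) is a consequence of Theorem \ref{obstruction}.

\begin{lemma}\label{nostable}
No subadditive $\nu\in\cW(X)$ satisfies
$\|x\|\le\nu(x)\le D\|x\|$ on $X$.
\end{lemma}

\begin{proof}
We work in $X_K$ and identify $\cH$ with $\{0\}\oplus\cH$. Let
$x_0=(1,0)$. For $\sigma=\tau_1\dots\tau_k$ write
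$e_l=\tau_1\dots\tau_l$, and let $\cN_\sigma$ consist of the vectors
$$(y,u)=\Big(\prod_{l\le k}\gamma_{e_{l-1}}(s_l,\tau_l),\
\sum_{l\le k}g_l(s_l)\Big),\qquad s_l\in S_{e_{l-1}}.$$
Condition (i) of Theorem \ref{obstruction} was checked above, and
(ii) follows from \eqref{partition}.

Take such a vector with $k=K$. Then $\|y\|_1=1$. The expansion
\eqref{expansion} gives $f_e=(\one_{\{e=e_l\}}-1/b)R_{s_l}$ if
$e^-=e_{l-1}$, and $f_e=0$ if $e^-$ is not on the branch. By Lemma
\ref{chains}, for $|h|\le1$,
$$|\langle h,u\rangle-\Lambda_h(y)|\le
\sum_{e_l\notin P(h)}|\langle h,g_l(s_l)\rangle|+K/b\le C.$$
So these vectors have norm at most $C$. On the other hand
$\Lambda_h(1)=0$. Hence $\|x_0+g_1+\dots+g_K\|=1+\sqrt K$ for all
unit vectors $g_k\in\cH_k$. Theorem \ref{obstruction} yields
$\sqrt K\le CD$ for every $K$, which is impossible.
\end{proof}

Lemmas \ref{embeds} and \ref{nostable}, together with Lemma
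\ref{facts}(3), prove Theorem \ref{main}.

\section{Uniformly convex spaces}

A subspace of $L_0$ with nontrivial type embeds into $L_1$, by the
Nikishin--Maurey factorization theorem (see \cite{Ni,BL}). So the
space of Theorem \ref{main} cannot be made uniformly convex. For
reflexive representations there is no such restriction.

\begin{thm}\label{uc}
There is a separable uniformly convex Banach space $X$ with the
following properties.
\begin{itemize}
\item[(a)] $X$ is reflexively representable.
\item[(b)] No subadditive function in $\cW(X)$ is equivalent to the
norm. In particular $X$ has no equivalent stable norm.
\end{itemize}
\end{thm}

In this section $p=4/3$. Call a separable Banach space {\it
admissible} if it is stable and satisfies Clarkson's inequality
$$(\|x+y\|^4+\|x-y\|^4)^{1/4}\le2^{1/4}(\|x\|^p+\|y\|^p)^{1/p}.$$
Admissible spaces are uniformly convex, and $\R$ is admissible. By
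Lemma \ref{facts}(2) and Minkowski's inequality, the class is closed
under subspaces and, for $p\le r\le4$, under countable $\ell_r$-sums
and $E\mapsto L_r(\mu;E)$ with $\mu$ separable.

\begin{lemma}\label{gadget}
For every $n$ there are admissible spaces $Z_1,\dots,Z_n$, a
separable Hilbert space $\cH$, contractions $J_i:Z_i\to\cH$ and tied
sets $M_i\subset\cH$ of unit vectors such that:
\begin{enumerate}
\item every element of $M_i$ is $J_iz$ for some unit vector
$z\in Z_i$;
\item $|\langle J_iz,J_jz'\rangle|\le\|z\|\|z'\|/n$ for $i\ne j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a,c\ge0$ define $\psi(a,c)$ by
$$\psi(a,c)^p=\min\big\{\tfrac12(a^2+u^2)^{p/2}+\tfrac12v^p:
u,v\ge0,\ u+v=2c\big\}.$$
Let $\psi_0(a,c)^p$ be the value at $u=v=c$. If $a,c>0$, then the
derivative along $u+v=2c$ does not vanish there, so $\psi<\psi_0$.
Let $\kappa^2$ be the minimum of $\frac14\psi^2+(a^4+c^4)^{1/2}$ on
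the arc $a^2+c^2=1$. This function is at least $1$ at the endpoints
of the arc and less than $1$ at its midpoint. So $a,c>0$ at every
minimum point. Fix one such point $(a_0,c_0)$.

Let $E$ be admissible, and let $\xi_i$, $i\in\N$, be independent and
uniform in $\{0,1\}$. Let $E_+$ consist of the pairs $z=(x,f)$ with
$x\in\ell_2(E)$ and $f\in L_p(\ell_2(E))$ such that each coordinate
$f_j$ depends only on the $\xi_i$ with $i<j$. Define $E_-$ in the
same way with $i>j$. Put $y=\E f$, $a=\|x\|$, $c=\|y\|$ and
\begin{gather*}
G(z)^p=\E\Big(\sum_i\xi_i\|x_i\|^2+\sum_j\|f_j\|^2\Big)^{p/2},\\
\|z\|^2=\kappa^{-2}\big(\tfrac14G(z)^2+(a^4+c^4)^{1/2}\big).
\end{gather*}
The spaces $E_\pm$ are admissible. The {\it profile} of $z$ is
$$t=\big((\|x_i\|)_i,(\|y_j\|)_j\big)\in\ell_2\oplus\ell_2.$$
Choose probability vectors $(\mu_i)$, $(\mu'_j)$ with
$\|x_i\|^2=\mu_ia^2$ and $\|y_j\|^2=\mu'_jc^2$. By concavity,
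$$G(z)^p\ge\sum_{i,j}\mu_i\mu'_j\,
\E\big(\xi_ia^2+\|f_j\|^2/\mu'_j\big)^{p/2},$$
where only the $j$ with $\mu'_j>0$ are included. The variable
$\|f_j\|/\sqrt{\mu'_j}$ has mean at least $c$. Condition on $\xi_i$
and apply Jensen's inequality to the convex increasing function
$s\mapsto(\xi_ia^2+s^2)^{p/2}$. Each expectation is then at least
$\psi(a,c)^p$, and it is at least $\psi_0(a,c)^p$ when $f_j$ is
independent of $\xi_i$. So on $E_\pm$
\begin{equation}\label{profile}
G(z)^p\ge\psi(a,c)^p+\theta_\pm\cdot\big(\psi_0(a,c)^p-\psi(a,c)^p\big),
\end{equation}
where $\theta_+=\sum_{i\ge j}\mu_i\mu'_j$ and
$\theta_-=\sum_{i\le j}\mu_i\mu'_j$. In particular $|t|\le\|z\|$.

There is an absolute constant $\rho<1$ with the following property:
if $E,E'$ are admissible and $t,t'$ are the profiles of unit vectors
of $E_+$ and $E'_-$, then $\langle t,t'\rangle\le\rho$. Otherwise,
along some sequence, $|t|\to1$ and $|t-t'|\to0$. We may assume that
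$(a,c)$ converges. By \eqref{profile} the limit is a minimum point on
the arc, so $\psi<\psi_0$ there. Then \eqref{profile} forces
$\theta_+(t)\to0$ and $\theta_-(t')\to0$. But the probability vectors
of $t$ and $t'$ become close in $\ell_1$, and
$\theta_+(t)+\theta_-(t)\ge1$. This is a contradiction.

Now iterate. For the empty word let $Z_\emptyset=\cH^0=\R$, with
$J_\emptyset$ the identity and $M_\emptyset=\{1\}$. Put
$\cH^{d+1}=\ell_2(\cH^d)\oplus\ell_2(\cH^d)$, and let $U_i,U'_j$ be
the coordinate embeddings of $\cH^d$ into the two summands. For
$\omega\in\{+,-\}^d$ put
\begin{gather*}
Z_{\omega\pm}=(Z_\omega)_\pm,\qquad
J_{\omega\pm}(x,f)=\big((J_\omega x_i)_i,(J_\omega y_j)_j\big),\\
M_{\omega\pm}=\{a_0U_ig+c_0U'_jg':g,g'\in M_\omega,\ \pm(j-i)>0\}.
\end{gather*}
By induction the $J_\omega$ are contractions, and
$$|\langle J_\omega z,J_{\omega'}z'\rangle|\le\rho^r\|z\|\|z'\|$$
if $\omega,\omega'$ have equal length and differ in $r$ places.

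Property (1) also follows by induction. Let $g=J_\omega z$ and
$g'=J_\omega z'$ with unit vectors $z,z'$, and let $u,v$ attain
$\psi(a_0,c_0)$. Take $x_i=a_0z$ and $f_j=(u\xi_i+v(1-\xi_i))z'$,
with all other coordinates zero. This is a unit vector of
$Z_{\omega\pm}$ with the required image.

Suppose that the sets $M_\omega$, $|\omega|=d$, are tied by
ultrafilters $\fp_\omega$. Fix a free ultrafilter on $\N$ and, taking
limits in $i$ and $j$ along it, define
$$\fq_\omega(\varphi)=\lim_i\lim_{g\to\fp_\omega}\varphi(a_0U_ig),\qquad
\fq'_\omega(\varphi)=\lim_j\lim_{g\to\fp_\omega}\varphi(c_0U'_jg).$$
Up to $\approx$ these do not depend on $\omega$. Moreover
$\fq_\omega+\fq'_\omega$ contains $M_{\omega+}$, and
$\fq'_\omega+\fq_\omega$ contains $M_{\omega-}$. So the sets of the
next level are tied too.

Finally choose $r$ with $\rho^r\le1/n$, and $n$ words of equal length
any two of which differ in at least $r$ places.
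\end{proof}

Fix $K\ge2$ and use the alphabet $\{+1,-1\}$. For $1\le k\le K$ apply
Lemma \ref{gadget} with $n=2^{k-1}$. This gives spaces $Z_\sigma$,
contractions $J_\sigma:Z_\sigma\to\cH_k$ and tied sets $M_\sigma$,
indexed by the words of length $k-1$. Let $\cH$ be the orthogonal sum
of $\cH_1,\dots,\cH_K$. For $z=(z_\sigma)_{|\sigma|<K}$ with
$z_\sigma\in Z_\sigma$, put $L_\sigma(z)=0$ if $|\sigma|=K$, and
otherwise
$$L_\sigma(z)^4=\|z_\sigma\|^4+
\big(L_{\sigma+}(z)^p+L_{\sigma-}(z)^p\big)^{4/p}.$$
The norm $\|z\|=L_\emptyset(z)$ makes $Y_K=\bigoplus_\sigma Z_\sigma$
an admissible space. Hence $Y=(\bigoplus_KY_K)_{\ell_2}$ is
admissible.

For $\lambda,s,t\ge0$ let $\theta(\lambda,s,t)$ be the point of
$[-1,1]$ nearest to the number $2(s-t)/\max(\lambda,s,t)$, with
$\theta(0,0,0)=0$. Put
$$\theta_\sigma(z)=\theta\big(\|z_\sigma\|,L_{\sigma+}(z),L_{\sigma-}(z)\big),
\qquad\Omega(z)=\sum_\sigma\theta_\sigma(z)J_\sigma z_\sigma\in\cH.$$
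For $h\in\cH$ with $|h|\le1$ put
$A_\sigma^2=\sum_{\sigma'\succeq\sigma}\|J_{\sigma'}^*h\|^2$, so that
$A_\sigma=0$ if $|\sigma|=K$. By Lemma \ref{gadget}(2), a Gram matrix
estimate on each level gives $A_\emptyset^2\le2$. Let $\eps_\sigma=1$
if $A_{\sigma+}\ge A_{\sigma-}$, and $\eps_\sigma=-1$ otherwise. Put
$$\Lambda_h(z)=\sum_\sigma\eps_\sigma\langle h,J_\sigma z_\sigma\rangle,
\qquad r_h(z)=\langle h,\Omega(z)\rangle-\Lambda_h(z).$$

\begin{lemma}\label{holder}
$|r_h(z)-r_h(z')|\le C\|z-z'\|^{1/2}(\|z\|+\|z'\|)^{1/2}$.
\end{lemma}

\begin{proof}
Since $p<2$, we always have
\begin{equation}\label{super}
A_{\sigma+}L_{\sigma+}(z)+A_{\sigma-}L_{\sigma-}(z)\le A_\sigma L_\sigma(z).
\end{equation}
Call $\sigma$ {\it bad} for $z$ if $\theta_\sigma(z)\ne\eps_\sigma$.
We show that for a bad $\sigma$ the right side of \eqref{super} can
be multiplied by an absolute constant $\delta<1$. By symmetry let
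$\eps_\sigma=1$, and write $(\lambda,s,t)$ for the arguments of
$\theta_\sigma(z)$. As $\theta=1$ when $s\ge\max(\lambda,2t)$, there
are two cases.
\begin{itemize}
\item[(a)] $s\le2t$. Equality in
$A_+s+A_-t\le(A_+^2+A_-^2)^{1/2}(s^p+t^p)^{1/p}$, for nonzero pairs,
requires $st=0$ and $(A_+,A_-)$ proportional to $(s,t)$. This is
impossible when $A_+\ge A_-$ and $s\le2t$. Compactness gives
$\delta$.
\item[(b)] $2t<s<\lambda$. Then $(s^p+t^p)^{1/p}\le2\lambda$, and
hence $(s^p+t^p)^{1/p}\le(16/17)^{1/4}L_\sigma(z)$.
\end{itemize}
Let $d=z-z'$ and
$\Phi_\sigma=A_\sigma(L_\sigma(z)L_\sigma(d))^{1/2}$. By the
Cauchy--Schwarz inequality,
$\Phi_{\sigma+}+\Phi_{\sigma-}\le\Phi_\sigma$, with an extra factor
$\delta^{1/2}$ if $\sigma$ is bad for $z$. Telescoping gives
\begin{equation}\label{bad}
\sum_{\sigma\text{ bad for }z}A_\sigma\big(L_\sigma(z)L_\sigma(d)\big)^{1/2}
\le C\|z\|^{1/2}\|d\|^{1/2}.
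\end{equation}
The same holds with $z'$ in place of $z$.

Put $R_\sigma(z)=(\theta_\sigma(z)-\eps_\sigma)z_\sigma$. Each
argument of $\theta_\sigma$ changes by at most $L_\sigma(d)$ from $z$
to $z'$. So
$|\theta_\sigma(z)-\theta_\sigma(z')|\,\|z_\sigma\|\le6L_\sigma(d)$,
and $\|R_\sigma(z)-R_\sigma(z')\|\le8L_\sigma(d)$. Also
$\|R_\sigma(z)\|\le2L_\sigma(z)$, and $R_\sigma(z)=0$ unless $\sigma$
is bad for $z$. Take the geometric mean of the two resulting bounds
for $\|R_\sigma(z)-R_\sigma(z')\|$, and insert it into
$$|r_h(z)-r_h(z')|\le\sum_\sigma A_\sigma\|R_\sigma(z)-R_\sigma(z')\|.$$
The lemma now follows from \eqref{bad}.
\end{proof}

On $X_K=Y_K\oplus\cH$ define a norm and a function $N_K$ by
$$\|(z,u)\|=\|z\|+\sup_{|h|\le1}|\langle h,u\rangle-\Lambda_h(z)|,\qquad
N_K(z,u)=\|z\|+|u-\Omega(z)|.$$
Lemma \ref{holder} with $z'=0$ shows that they are equivalent,
uniformly in $K$. In general it gives
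$$|N_K(x)-N_K(x')|\le C\|x-x'\|^{1/2}(\|x\|+\|x'\|)^{1/2}.$$
Let $X=(\bigoplus_KX_K)_{\ell_2}$ and $N(x)^2=\sum_KN_K(x_K)^2$. Then
$N$ is equivalent to the norm. By the Cauchy--Schwarz inequality it
satisfies the last estimate too, so it is uniformly continuous on
bounded sets.

The vectors with zero $Y_K$-components form a Hilbert subspace of
$X$. The quotient is isomorphic to $Y$, because
$\|(z,\Omega(z))\|\le C\|z\|$. Superreflexivity is a three-space
property \cite{ELP}. Hence $X$ has an equivalent uniformly convex
norm, by Enflo's theorem (see \cite{BL}). Assertions (a) and (b) are
not affected by this renorming.

\begin{lemma}\label{wap}
$N\in\cW(X)$. Hence $X$ is reflexively representable.
\end{lemma}

\begin{proof}
Let $\fp,\fq$ be bounded ultrafilters on $X_K$. The spaces $Z_\sigma$
are stable, so each triple
$(\|z_\sigma\|,L_{\sigma+}(z),L_{\sigma-}(z))$ has the same limit
$v_\sigma$ along $\fp+\fq$ and $\fq+\fp$. If $v_\sigma\ne0$, then
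$\theta_\sigma(z)\to\theta(v_\sigma)$. If $v_\sigma=0$, then
$z_\sigma\to0$. So in both limits we may replace $u-\Omega(z)$ by the
linear expression $u-\sum\theta(v_\sigma)J_\sigma z_\sigma$. As $\cH$
and $Y_K$ are stable, $N_K\in\cW(X_K)$.

Now let $\fp,\fq$ be bounded ultrafilters on $X$ and let $\eps>0$.
Choose $K_0$ such that
$$\sum_{K>K_0}\Big(\lim_{x\to\fp}\|x_K\|^2+\lim_{y\to\fq}\|y_K\|^2\Big)<\eps^2,$$
and let $\pi$ be the projection onto the coordinates $K>K_0$. For
fixed $x$ and $\fq$-almost all $y$, the vectors $\pi x$ and $\pi y$
are within $\eps$ of two disjointly supported vectors. The same holds
for fixed $y$ and $\fp$-almost all $x$. The function $N^2$ is
additive on disjointly supported vectors and uniformly continuous on
bounded sets. So both iterated limits of $N(x+y)^2$ differ from
$$\sum_{K\le K_0}\lim_{x\to\fp}\lim_{y\to\fq}N_K(x_K+y_K)^2
+\lim_{x\to\fp}N(\pi x)^2+\lim_{y\to\fq}N(\pi y)^2$$
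by a quantity which tends to $0$ with $\eps$. Hence they coincide.
\end{proof}

\begin{lemma}\label{nostable2}
No subadditive $\nu\in\cW(X)$ satisfies
$\|x\|\le\nu(x)\le D\|x\|$ on $X$.
\end{lemma}

\begin{proof}
We work in $X_K$ with $x_0=0$. Let $x\in\cN_\sigma$ and
$g\in M_\sigma$. Choose a unit vector $v\in Z_\sigma\subset Y_K$ with
$J_\sigma v=g$, and put $x+(\tau v,g)$ into $\cN_{\sigma\tau}$ for
$\tau=\pm1$. Then the hypotheses of Theorem \ref{obstruction} hold
with $b=2$.

Let $(z,u)\in\cN_{\tau_1\dots\tau_K}$. The vector $z$ has a unit
coordinate $\tau_kv_k$ at each word $\sigma_k=\tau_1\dots\tau_{k-1}$,
and its other coordinates vanish. So $\|z\|=K^{1/4}$ and
$\theta_{\sigma_k}(z)=\tau_k$ for $k<K$, while
$\theta_{\sigma_K}(z)=0$. Also $u=\sum_kJ_{\sigma_k}v_k$. Thus
$|u-\Omega(z)|=1$ and $\|(z,u)\|\le CK^{1/4}$. Theorem
\ref{obstruction} gives $K^{1/2}\le CDK^{1/4}$ for every $K$, which
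is impossible.
\end{proof}

Lemmas \ref{wap} and \ref{nostable2} prove Theorem \ref{uc}.

\section{Heisenberg groups of stable spaces}

The generalized Heisenberg group $H(E)$ of a normed space $E$ is
$\R\times E\times E^*$ with the product
$$(a,x,f)(a',x',f')=(a+a'+f(x'),\,x+x',\,f+f').$$
Megrelishvili \cite{Me2} proved that $H(L_4)$ is reflexively
representable. He also proved that $E^*$ is {\it relatively minimal}
in $H(E)$: every injective continuous homomorphism of $H(E)$ into a
Hausdorff topological group restricts to a topological embedding of
$E^*$ \cite[Theorem 2.2]{Me2}. The second result shows that the first
does not extend to all stable uniformly convex spaces.

\begin{thm}\label{heis}
Let $Y$ be the stable uniformly convex space of the previous section.
Then $Y^*$ is not reflexively representable. Every continuous
homomorphism $H(Y)\to Is(V)$, with $V$ reflexive, is trivial on the
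center.
\end{thm}

\begin{proof}
Suppose that $Y^*$ is reflexively representable. By Lemma
\ref{facts}(1) there is a wap function $\varphi$ on $Y^*$ with
$\varphi(0)=1$ and $\varphi(f)=0$ for $\|f\|\ge1$. In the
construction of $Y_K$ take two distinct words $\sigma,\sigma'$ of
length $K-1$. The space $Z_\sigma^*$ embeds isometrically into $Y^*$,
so $\varphi\circ J_\sigma^*\in\cW(\cH_K)$. By Lemma \ref{gadget},
$\|J_\sigma^*g\|=1$ on $M_\sigma$, and $\|J_\sigma^*g\|\le2^{1-K}$ on
$M_{\sigma'}$. For large $K$ the function $\varphi\circ J_\sigma^*$
therefore vanishes on $M_\sigma$ and exceeds $1/2$ on $M_{\sigma'}$.
This is impossible, since the two sets are tied.

Now let $\pi:H(Y)\to Is(V)$ be nontrivial on the center $\R$. Compose
$\pi$ with the automorphisms $(a,x,f)\mapsto(ta,tx,f)$, for all
rational $t\ne0$, and take the $\ell_2$-sum. We get a continuous
representation on a reflexive space which is injective on the center.
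All commutators are central, so every element of its kernel commutes
with the whole group. Hence the representation is injective. By
relative minimality it embeds $Y^*$, contrary to the first assertion.
\end{proof}

The dual of the space $X$ of Theorem \ref{uc} contains a copy of
$Y^*$, so it is not reflexively representable. We do not know whether
a reflexive space $E$ must have an equivalent stable norm when both
$E$ and $E^*$ are reflexively representable.

\end{document}
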